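\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\boldsymbol A}
\newcommand{\bB}{\boldsymbol B}
\newcommand{\uH}{\underline H}
\newcommand{\ud}{\underline\delta}
\newcommand{\ve}{\mathsf v}
\newcommand{\ed}{\mathsf e}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\Ip}{\operatorname{I}_p}
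\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\LT}{LT}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Error bounds for tails in sparse random hypergraphs]{Near-optimal error bounds for joint tails of homomorphism counts in the sparse Erd\H os--R\'enyi hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cook, Dembo and Pham showed that the joint tail exponents of homomorphism counts in the $r$-uniform Erd\H os--R\'enyi hypergraph are given to leading order by an entropic variational problem. We determine the worst-case error of this approximation up to logarithmic factors. For the upper tail the additive error is $O(n^{r-1}\log^3 n)$, uniformly for densities $p\ge n^{-1/\Delta}$, where $\Delta$ is the maximum degree, and with no perturbation of the thresholds. For every $r,\Delta\ge2$ it can be as large as a constant times $n^{r-1}\log n$. For the lower tail we obtain a bound that is sharp up to one logarithm. The proofs replace regularity and counting lemmas by a scheme that forecasts the edges along a random ordering of the vertices.
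\end{abstract}

\section{Introduction}

\subsection{Overview}
Fix $r\ge2$ and let $\cI=\binom{[n]}r$. An element $Q$ of $\cQ=[0,1]^{\cI}$ is a weighted $r$-graph. It is also the mean of a product measure $\mu_Q$ on the set $\cA=\{0,1\}^{\cI}$ of $r$-graphs on $[n]$. The constant $Q\equiv p$ gives the law $\mu_p$ of the Erd\H os--R\'enyi $r$-graph $\bA$, and the relative entropy of $\mu_Q$ with respect to $\mu_p$ is
\[
\Ip(Q)=\sum_{I\in\cI}\Ip(Q_I),\qquad \Ip(q)=q\log\frac qp+(1-q)\log\frac{1-q}{1-p}.
\]
For an $r$-graph $H$ with $\ve(H)$ vertices and $\ed(H)\ge1$ edges, put
\[
t(H,Q)=n^{-\ve(H)}\sum_{\phi:V(H)\to[n]}\ \prod_{e\in E(H)}Q_{\phi(e)},\qquad t_p(H,Q)=p^{-\ed(H)}t(H,Q),
\]
where $Q_J=0$ if $|J|<r$. Given $\uH=(H_1,\dots,H_m)$ and $\ud=(\delta_1,\dots,\delta_m)$, the joint tail exponents and their mean-field approximations are
\begin{align*}
\UT&=-\log\P\big(t_p(H_k,\bA)\ge1+\delta_k\ \forall k\big),&
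\Phi&=\inf\{\Ip(Q):t_p(H_k,Q)\ge1+\delta_k\ \forall k\},\\
\LT&=-\log\P\big(t_p(H_k,\bA)\le1-\delta_k\ \forall k\big),&
\Psi&=\inf\{\Ip(Q):t_p(H_k,Q)\le1-\delta_k\ \forall k\}.
\end{align*}
Let $\Delta_k$ be the maximum degree of $H_k$, and let $\Delta_{\min},\Delta_{\max}$ be the least and greatest of the $\Delta_k$.

The main theorem of Cook, Dembo and Pham \cite[Theorem 1.1]{CDP} says that $\UT$ agrees with $\Phi$, and $\LT$ with $\Psi$, up to a factor $1+o(1)$ and an $o(1)$ change of $\ud$. It assumes $p\gg n^{-1/\max(\Delta_{\max},\Delta')}$ for the upper tail and $p\gg n^{-1/\Delta'}\log n$ for the lower tail. Here $\Delta'$ is a parameter of $\uH$ that equals $\Delta_{\max}+1$ for cliques. We ask how large the differences $\Phi-\UT$ and $\Psi-\LT$ can be.

For the lower tail we need one more exponent. Let $\rho=\rho(\uH)$ be the least number $\rho\ge1/(r-1)$ such that, for every $k$,
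\begin{equation}\label{rho}
\ed(F)-1\le\rho\,(\ve(F)-r),\qquad \ed(H_k)-\ed(H')\le\rho\,(\ve(H_k)-\ve(H'))
\end{equation}
for all subgraphs $F\subseteq H_k$ with at least one edge and all homomorphic images $H'$ of $H_k$. Deleting a vertex destroys at most $\Delta_{\max}$ edges, so $\rho\le\Delta_{\max}$. Throughout,
\[
L=1+\log(1/p).
\]

\begin{thm}\label{main}
Fix $r$-graphs $H_1,\dots,H_m$ and $\eps\in(0,1/2)$. There is $C=C(\uH,\eps)$ such that the following hold for all $n\ge C$.

\smallskip\noindent\underline{Joint upper tail}: If $p\ge n^{-1/\Delta_{\max}}$, and $0<\delta_k\le1/\eps$ and $(1+\delta_k)p^{\ed(H_k)}\le1-\eps$ for all $k$, then
\begin{equation}\label{UT}
-Cn^{r-1}L\ \le\ \Phi-\UT\ \le\ Cn^{r-1}L^2\log\Big(2+\frac{np^{\Delta_{\min}}}{L}\Big).
\end{equation}

\smallskip\noindent\underline{Joint lower tail}: If $n^{-1/\rho}\le p\le1-\eps$ and $0<\delta_k\le1-\eps$ for all $k$, then, with $w=np^\rho$,
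\begin{equation}\label{LT}
-C\,\frac{n^rp}{w}\ \le\ \Psi-\LT\ \le\ C\,\frac{n^rp}{w}\log(2w).
\end{equation}
\end{thm}

The principal result is \eqref{UT}. It gives $|\Phi-\UT|=O(n^{r-1}\log^3n)$ uniformly in $p$, including the sparse regime, where the deviation is carried by a vanishing fraction of the edges. Up to logarithms, this error is the cost of joining a single vertex to everything.

For fixed $\ud$ it is known that
\begin{equation}\label{sizes}
\Phi\gs n^rp^{\Delta_{\min}}\log(1/p)\quad\text{if }\Delta_{\min}\ge2,\qquad\qquad \Psi\gs n^rp;
\end{equation}
see \cite[Lemmas 7.2 and 8.1]{CDP}, which are taken from \cite{LiZh} and \cite{KoSa}. This gives the following.

\begin{cor}\label{cor}
In the setting of Theorem \ref{main}, fix $\ud$. If $\Delta_{\min}\ge2$ and $w'=np^{\Delta_{\min}}/L\ge2$, then $\UT=(1+O(\log w'/w'))\,\Phi$. If $w=np^\rho\ge2$, then $\LT=(1+O(\log w/w))\,\Psi$.
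\end{cor}

The powers of $n$ and $p$ in Theorem \ref{main} cannot be improved, and a logarithm is needed in \eqref{UT} even when $p$ is fixed.

\begin{thm}\label{sharp}
\textup{(a)} For all $r,\Delta\ge2$ there is an $r$-graph $H$ of maximum degree $\Delta$, with $\rho(H)=\Delta$, that has the following property. For each $\delta\in(0,1)$ there are $c,p_1>0$ such that, for large $n$ and all $n^{-1/\Delta}\le p\le p_1$,
\[
\Phi-\UT\ge c\,n^{r-1}L,\qquad \LT-\Psi\ge c\,\frac{n^rp}{np^\Delta}.
\]
\textup{(b)} For $r=2$, $H=K_{1,2}$, $p=1/(1+\ee^4)$ and $1+\delta=1/(4p^2)$, we have $\Phi-\UT\ge(\frac14-o(1))\,n\log n$.
\end{thm}

\begin{remark}
The proof in \cite{CDP} is quantitative. For one hypergraph, \cite[Proposition 7.1]{CDP} allows a relative error, and a shift of $\delta$, of order $(np^{\Delta'})^{-1/3}$ up to logarithms. For a clique of degree $\Delta$, Corollary \ref{cor} replaces $(np^{\Delta+1})^{-1/3}$ by $(np^\Delta)^{-1}$ and removes the shift.
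\end{remark}

\begin{remark}
It is suggested in \cite[\S1.4]{CDP} that the leading-order asymptotics should hold for $p\gg n^{-1/\Delta_{\max}}$. Corollary \ref{cor} confirms this for the lower tail. For the upper tail it does so up to a factor $(\log n)^{1/\Delta_{\max}}$, when $\Delta_{\min}\ge2$. If $\Delta'\le\Delta_{\max}$, then \cite{CDP} covers some smaller densities in the upper tail where \eqref{UT} gives no leading-order information.
\end{remark}

\subsection{Large deviations and sequential forecasting}
To prove $\mu_p(\cE)\le\ee^{-M}$ it suffices to find one probability measure $\nu$ with $\nu(A)\ge\ee^M\mu_p(A)$ for all $A\in\cE$. For each $A$ in a tail event, Brouwer's theorem supplies a product measure $\mu_Q$ that has essentially the required likelihood ratio at $A$. The difficulty is that $Q$ depends on $A$.

The log-odds of $Q_I$ are given by weighted counts of copies of the $H_k$ through $I$, formed from both $A$ and $Q$. If the vertices are exposed in random order, these counts can be estimated from the $\kappa$ vertices that precede $I$, at a cost of order $1/\kappa$. The unknown $Q$ is represented by a sample from $\mu_Q$. This sample is forecast alongside $A$, and its entropy cancels. Summing over the vertices gives an error of order $n^{r-1}\log n$ for fixed $p$.

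The sparse upper tail needs two more ideas. First, an unbiased estimate occasionally overshoots, and this happens on too many non-edges. We use instead the logarithm of a partition function over disjoint copies, which loses nothing on non-edges. Second, the remaining loss is proportional to a count in $A+Q$, for which we have no a priori bound. We absorb it by adding a small multiple of that same count to the tilt.

\subsection{Previous works}
The mean-field formula was proved for dense graphs by Chatterjee and Varadhan \cite{ChVa}, and for polynomially small $p$ in \cite{ChDe,El,CoDe,Au1}. For upper tails of subgraph counts in graphs, the leading order is now known in much wider ranges \cite{HMS,BaBa,BaKa,CHMS}. The last of these papers also shows that the mean-field formula can fail when $p$ is polynomially smaller than $n^{-1/\Delta}$. For hypergraphs the variational problem is studied in \cite{LiZh,CoNg}. For lower tails of copies of one hypergraph, Kozma and Samotij \cite{KoSa} reached the optimal range of $p$, and Kwan and Pham \cite{KwPh} treat the critical window.

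These results concern the leading order. The best general error bound we know of is Augeri's \cite{Au2}, which shifts the threshold by the Rademacher width of the set of gradients. For dense graphs this gives an error $O(n^{3/2})$, and the bound deteriorates as $p\to0$.

Several of our ingredients have a history. Linearizing by an averaged gradient appears in \cite{ChDe,Au1}. Random orderings are a standard tool in entropy arguments \cite{Ra}, and conditioning on a few coordinates underlies \cite{JKR,KoSa}. The cancellation of the entropy of an auxiliary sample is the ``bits-back'' argument of \cite{HvC}. Restricting to disjoint copies goes back to Erd\H os and Tetali \cite{ErTe}, and the logarithmic damping resembles Catoni's mean estimator \cite{Ca}. The hub construction is from \cite{LuZh}. The two-star model at edge density $1/2$, which we use for Theorem \ref{sharp}(b), is studied in \cite{RaSa}.

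\subsection{Discussion}
For graphs and fixed $p$, Theorems \ref{main} and \ref{sharp}(b) show that the worst-case error in the upper tail has order exactly $n\log n$. We expect that $|\Phi-\UT|=O(n^{r-1}\log n)$ throughout the range of \eqref{UT}. By Theorem \ref{sharp}(a) this would be optimal for $p=n^{-c}$. We have not proved it: our bound is larger by a factor of at most $L^2$. The loss comes from edges with $Q_I$ bounded away from $0$ and $1$, and removing it seems to require structural information about near-minimizers of $\Phi$. Sharpness is meant in the worst case over $\uH$, and particular hypergraphs may have smaller errors.

\subsection{Organization}
The tools common to both tails are in \S\ref{sec:tools}. We prove \eqref{UT} in \S\ref{sec:upper}, \eqref{LT} in \S\ref{sec:lower}, and Theorem \ref{sharp} in \S\ref{sec:sharp}.

\subsection{Notational conventions}
Constants implicit in $O(\cdot)$, $\ls$ and $\gs$ depend only on $\uH$ and $\eps$, and $n$ is large in terms of these. Inequalities between arrays, and scalar functions of arrays, are meant entrywise. We write $\langle U,U'\rangle=\sum_IU_IU'_I$ and $\ed_k=\ed(H_k)$. Under $\E_Q$ and $\Var_Q$ the law of $\bA$ is $\mu_Q$.

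Adding isolated vertices changes none of the quantities above. We therefore assume that all $H_k$ have the same vertex set $V$, of size $v=r+d$ with $d\ge1$. For any real array $U$, the normalized injective count is
\[
s_k(U)=n^{-v}p^{-\ed_k}\sum_{\phi:V\to[n]\text{ injective}}\ \prod_{e\in E(H_k)}U_{\phi(e)}.
\]
For $Q\in\cQ$ we have $\E_Q\,s_k(\bA)=s_k(Q)\le t_p(H_k,Q)\le\E_Q\,t_p(H_k,\bA)$.

\section{Forecasting along a random vertex ordering}\label{sec:tools}

\subsection{The forecasting lemma}
Put $\Lambda(h)=\log(1-p+p\ee^h)$. If $q=\Lambda'(h)$, then the Bernoulli$(q)$ law has density $a\mapsto\ee^{ah-\Lambda(h)}$ with respect to the Bernoulli$(p)$ law. Moreover $\Ip(q)=qh-\Lambda(h)$ and $\Lambda''(h)=q(1-q)$.

Order $[n]$ uniformly at random. For $I\in\cI$, let $S_I$ be the set of vertices that precede every vertex of $I$, and write $\kappa=|S_I|$. Given $\kappa$, the set $S_I$ is a uniform $\kappa$-subset of $[n]\setminus I$. Since $\P(\kappa=j)=\binom{n-j-1}{r-1}/\binom nr\le r/n$, we have
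\begin{equation}\label{harmonic}
\E\min(1,b/\kappa)\ls\frac bn\log\Big(2+\frac nb\Big)\qquad(b\ge1).
\end{equation}

\begin{lem}[Forecasting lemma]\label{forecast}
Let $\Theta\subset\R^m$ be a box with sides $n^{O(1)}$. For $\theta\in\Theta$, $I\in\cI$ and $S\subseteq[n]\setminus I$, let $f^\theta_{I,S}:\cA^2\to\R$ be a function that depends only on entries indexed by $r$-sets meeting $S$, and that is $n^{O(1)}$-Lipschitz in $\theta$. Then there is a probability measure $\nu$ on $\cA$ such that, for all $A\in\cA$, $\theta\in\Theta$ and $h\in\R^{\cI}$, with $Q=\Lambda'(h)$,
\begin{equation}\label{key}
\log\frac{\nu(A)}{\mu_p(A)}\ge\Ip(Q)+\langle h,A-Q\rangle-\sum_I\big(R_I(A_I)+R_I(Q_I)\big)-O(\log n).
\end{equation}
Here the regret $R_I$ is defined by
\[
R_I(a)=ah_I-\Lambda(h_I)-\E\big[a\hat h_I-\Lambda(\hat h_I)\big],\qquad \hat h_I=f^\theta_{I,S_I}(A,\bB),
\]
where $\bB\sim\mu_Q$ is independent of the ordering.
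\end{lem}

\begin{proof}
Fix $\theta$ and an ordering, and set
\[
G^\theta(A,B)=\sum_I\Big[(A_I+B_I)f^\theta_{I,S_I}(A,B)-2\Lambda\big(f^\theta_{I,S_I}(A,B)\big)\Big].
\]
If $J$ meets $S_I$ then $|S_J|<|S_I|$. We may thus run through $\cI$ in increasing order of $|S_I|$ and draw $A_I,B_I$ independently with mean $\Lambda'(f^\theta_{I,S_I})$. The resulting pair has law $\mu_p(A)\mu_p(B)\exp G^\theta(A,B)$. Let $\nu_\theta$ be its first marginal, averaged over orderings. By Jensen's inequality,
\[
\log\frac{\nu_\theta(A)}{\mu_p(A)}=\log\E\Big[\frac{\mu_p(\bB)}{\mu_Q(\bB)}\exp G^\theta(A,\bB)\Big]\ge\E\,G^\theta(A,\bB)-\Ip(Q).
\]
As $\bB_I$ is independent of $\hat h_I$,
\begin{align*}
\E\,G^\theta(A,\bB)&=\sum_I\E\big[(A_I+Q_I)\hat h_I-2\Lambda(\hat h_I)\big]\\
&=2\Ip(Q)+\langle h,A-Q\rangle-\sum_I\big(R_I(A_I)+R_I(Q_I)\big).
\end{align*}
Finally, $G^\theta$ is $n^{O(1)}$-Lipschitz in $\theta$. So $\Theta$ has a subset of size $n^{O(1)}$ that contains, for each $\theta$, a point $\theta'$ with $\nu_{\theta'}\ge\nu_\theta/\ee$. Take $\nu$ to be the average of the $\nu_{\theta'}$ over this subset.
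\end{proof}

The measure $\nu$ is fixed before $A$, whereas $\theta$ and $h$ may depend on $A$. We choose them as follows.

\begin{lem}\label{brouwer}
Let $\Theta=\prod_k[0,\lambda_k]$, and let $h:\cQ\times\Theta\to\R^{\cI}$ and $g_1,\dots,g_m:\cQ\to\R$ be continuous. There is $(Q,\theta)\in\cQ\times\Theta$ with $Q=\Lambda'(h(Q,\theta))$ and $\theta_kg_k(Q)=\lambda_kg_k(Q)_+$ for all $k$.
\end{lem}

\begin{proof}
Apply Brouwer's theorem to the map that sends $Q$ to $\Lambda'(h(Q,\theta))$ and $\theta_k$ to the point of $[0,\lambda_k]$ nearest to $\theta_k+g_k(Q)$. At a fixed point, $\theta_k=\lambda_k$ if $g_k(Q)>0$, and $\theta_k=0$ if $g_k(Q)<0$.
\end{proof}

\subsection{Sampling extensions}
List the edges of each $H_k$ as $e_1,\dots,e_{\ed_k}$. An \emph{extension of $I$ of type $k$} is a triple $\alpha=(k,j,\phi)$, where $\phi:V\to[n]$ is injective and $\phi(e_j)=I$. Its \emph{support} is the $d$-set $T_\alpha=\phi(V)\setminus I$. Put
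\[
\omega_\alpha(U,U')=n^{-v}p^{-\ed_k}\prod_{i<j}U_{\phi(e_i)}\prod_{i>j}U'_{\phi(e_i)},\qquad D^k_I(U,U')=\sum_\alpha\omega_\alpha(U,U'),
\]
the sum being over extensions of $I$ of type $k$. Telescoping gives the first of the identities
\begin{equation}\label{tele}
\langle D^k(U,U'),U-U'\rangle=s_k(U)-s_k(U'),\qquad\langle D^k(U,U),U\rangle=\ed_k\,s_k(U),
\end{equation}
and the second is immediate. The sets $\phi(e_i)$ with $i\ne j$ are distinct, lie in $I\cup T_\alpha$, and meet $T_\alpha$. In particular, extensions of $I$ with disjoint supports involve disjoint sets of entries.

Fix $I$ and condition on $\kappa\ge v$. A given $j$-subset of $[n]\setminus I$ lies in $S_I$ with probability $\sigma_j=\prod_{l<j}\frac{\kappa-l}{n-r-l}$. We have $\sigma_{i+j}\le\sigma_i\sigma_j$, and $\sigma_{d-i}/\sigma_d\ls(n/\kappa)^i$ for $i\le d$. Suppose that each extension $\alpha$ of $I$ has a weight $a_\alpha(B)$ that is nonnegative on $\cQ$ and is a multi-affine function of the entries $B_{\phi(e_i)}$, $i\ne j$. Define its sampled weight by
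\[
\hat a_\alpha=\sigma_d^{-1}a_\alpha(\bB)\mathbf 1\{T_\alpha\subseteq S_I\},\qquad\bB\sim\mu_Q.
\]
This depends only on entries that meet $S_I$. Conditionally on $\kappa$, the preceding remarks give $\E\,\hat a_\alpha=a_\alpha(Q)$ and
\begin{align}
\E\prod_{\alpha\in\mathcal F}\hat a_\alpha&\le\prod_{\alpha\in\mathcal F}a_\alpha(Q)&&\text{if the supports in $\mathcal F$ are pairwise disjoint},\label{disjoint}\\
\E\,\hat a_\alpha\hat a_\beta&\ls(n/\kappa)^i\,\E\,a_\alpha(\bB)a_\beta(\bB)&&\text{if }|T_\alpha\cap T_\beta|=i.\label{overlap}
\end{align}
We write $\alpha\sim\beta$ if $T_\alpha\cap T_\beta\ne\emptyset$. This includes the case $\alpha=\beta$.

\subsection{Change of measure}
Lower bounds on probabilities come from the usual tilting argument.

\begin{lem}\label{tilt}
Let $p\le1-\eps'$ and $\mu_Q(\cE)\ge c$, where $\eps',c\gs1$. Then $-\log\mu_p(\cE)\le\Ip(Q)+O(1+\sqrt{\mathcal V})$, where $\mathcal V=L^2\sum_IQ_I$ if $Q\ge p$, and $\mathcal V=n^rp$ if $Q\le p$.
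\end{lem}

\begin{proof}
Under $\mu_Q$, the variable $Y=\log(\mu_Q(\bA)/\mu_p(\bA))$ has mean $\Ip(Q)$. An entry $q=Q_I$ contributes $q(1-q)\log^2\frac{q(1-p)}{p(1-q)}$ to its variance. This is $O(qL^2)$ for $q\ge p$ and $O(p)$ for $q\le p$. By Chebyshev's inequality, $Y\le\Ip(Q)+O(\sqrt{\mathcal V})$ on a subset of $\cE$ of $\mu_Q$-measure at least $c/2$. Integrate $\ee^{-Y}$ over that subset.
\end{proof}

\section{Proof of Theorem \ref{main} -- the upper tail}\label{sec:upper}

In this section $u_k=1+\delta_k$ and $w_k=np^{\Delta_k}\ge1$. The hypotheses imply $1-p\gs1$.

\subsection{Removing vertices and adding hubs}
Let $U\ge p$, let $W\subseteq V$, and let $\psi:V\setminus W\to[n]$ be injective. There are $\gs n^{|W|}$ injections $\phi:V\to[n]$ extending $\psi$, and at most $\Delta_k|W|$ edges of $H_k$ meet $W$. Hence, for any $E\subseteq E(H_k)$,
\begin{equation}\label{remove}
\prod_{e\in E,\ e\cap W=\emptyset}U_{\psi(e)}\ \ls\ w_k^{-|W|}\sum_{\phi\supseteq\psi}\ \prod_{e\in E}U_{\phi(e)}.
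\end{equation}
A non-injective map on $V$ restricts to an injection with the same image on some $V\setminus W$, where $W\ne\emptyset$. This restriction determines the map up to $O(1)$ choices. So \eqref{remove} gives
\begin{equation}\label{hominj}
t_p(H_k,X)\le s_k(X)+O\big(s_k(U)/w_k\big)\qquad\text{for }X\in\cQ\text{ and }U\ge\max(X,p).
\end{equation}

\begin{lem}\label{hub}
There is $C_1=O(1)$ such that the following holds with $\lambda_k=C_1n^{r-1}w_kL$. If $Q\in\cQ$, $Q\ge p$, and $u'_kp^{\ed_k}\le1-\eps/2$ for all $k$, then some $Q'\in\cQ$ with $Q'\ge Q$ has $s_k(Q')\ge u_k'$ for all $k$ and
\[
\Ip(Q')\le\Ip(Q)+\sum_k\lambda_k\big(u'_k-s_k(Q)\big)_++mn^{r-1}L.
\]
\end{lem}

\begin{proof}
Suppose $s_k(Q)<u'_k$, and let $\bar Q$ be the average entry of $Q$. Averaging the inequality $\prod_eQ_{\phi(e)}\ge1-\sum_e(1-Q_{\phi(e)})$ over injective $\phi$ shows that $1-\bar Q\gs1$.

Choose a vertex $v_0$ of degree $\Delta_k$ in $H_k$ and an edge $e_0\ni v_0$. For $z\in[n]$, consider raising to $1$ all entries $Q_I$ with $z\in I$. No product $\prod_eQ_{\phi(e)}$ decreases, and one with $\phi(v_0)=z$ increases by at least $p^{\ed_k-\Delta_k}(1-Q_{\phi(e_0)})$. On average over $z$, the increase of $s_k$ is therefore $\gs(1-\bar Q)/w_k\gs1/w_k$. The increase of $\Ip$ is at most $n^{r-1}L$. Repeating with the best $z$, we reach $u_k'$ within $1+C_1w_k(u'_k-s_k(Q))_+$ steps. Do this for each $k$ in turn.
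\end{proof}

Taking $u'_k=u_k$ and using $s_k\le t_p(H_k,\cdot)$, we get, for all $Q\in\cQ$ with $Q\ge p$,
\begin{equation}\label{penalty}
\Phi\le\Ip(Q)+\sum_k\lambda_k\big(u_k-s_k(Q)\big)_++mn^{r-1}L.
\end{equation}

\subsection{A forecast that does not overshoot}
The next lemma identifies two properties of a forecast that make its regret small. The factor $a$ in the conclusion is essential, since it means that nothing is lost on non-edges.

\begin{lem}\label{scalar}
Let $h,b\ge0$, and let $X\ge0$ be a random variable with $\E\,\ee^X\le\ee^h$ and $\E X\ge h-hb$. Then for $a\in[0,1]$,
\[
ah-\Lambda(h)-\E[aX-\Lambda(X)]\ls aLb,
\]
in the sense of an upper bound with an absolute constant.
\end{lem}

\begin{proof}
Both sides are affine in $a$. Jensen's inequality gives $\E\Lambda(X)\le\log(1-p+p\,\E\,\ee^X)\le\Lambda(h)$, which is the case $a=0$. It also bounds the left side at $a=1$ by $hb$, so we may assume $a=1$ and $h>4L$.

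Put $\ell(z)=\Lambda(z)-z$ and $Y=X-h$. We must bound $\E\,\ell(X)-\ell(h)$. The function $\chi(y)=\ee^y-1-y$ satisfies $\chi(y)\ge\frac13\min(y^2,|y|)$, and the hypotheses give $\E\chi(Y)\le hb$. On $[0,\infty)$ we have $-L\le\ell\le0$. For $z\ge h/2$, both $-\ell'(z)$ and $\ell''(z)$ are nonnegative and at most $\ee^{L-z}\le\ee^{-h/4}\le4/h$. We claim that
\[
\ell(X)-\ell(h)\le\ell'(h)Y+\frac{12L}{h}\chi(Y).
\]
If $X\ge h/2$, this holds because the Taylor remainder is at most $\frac4h\min(Y^2,|Y|)$. If $X<h/2$, the left side is at most $L$, while $\ell'(h)Y\ge0$ and $\chi(Y)\ge h/6$. Taking expectations gives $\E\,\ell(X)-\ell(h)\le4b+12Lb$.
\end{proof}

For a finite family of extensions with nonnegative weights $x_\alpha$, let
\[
\cZ(x)=\sum_{\mathcal F}\prod_{\alpha\in\mathcal F}x_\alpha\ \ge1,
\]
where $\mathcal F$ runs over the subfamilies with pairwise disjoint supports, including the empty one.

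\begin{lem}\label{hardcore}
We have $0\le\partial\log\cZ/\partial x_\alpha\le1$ and $\log\cZ(x)\ge\sum_\alpha x_\alpha-\sum_{\alpha\sim\beta}x_\alpha x_\beta$.
\end{lem}

\begin{proof}
The derivative $\cZ_\alpha=\partial\cZ/\partial x_\alpha$ is the same sum restricted to extensions $\beta\not\sim\alpha$. Hence $\cZ_\alpha\le\cZ\le\cZ_\alpha\prod_{\beta\sim\alpha}(1+x_\beta)$, and so $1\ge\cZ_\alpha/\cZ\ge1-\sum_{\beta\sim\alpha}x_\beta$. Integrate along the segment from $0$ to $x$.
\end{proof}

\subsection{Upper bound for the upper tail probability}
We prove the right inequality in \eqref{UT}. Set
\[
\zeta_k=\frac L{w_k}\log\Big(2+\frac{w_k}L\Big),\qquad\xi_k=C_2\zeta_k,
\]
where $C_2$ is a constant to be chosen in Step 3. The implicit constants in Steps 1 and 2 do not depend on it. Let $\lambda_k^*=\lambda_k$ if $\xi_k\le1$ and $\lambda_k^*=0$ otherwise, and let $\Theta=\prod_k[0,\lambda_k^*]$.

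\smallskip\noindent\emph{Step 1: the forecasts and the tilt.}
For $\theta\in\Theta$ and $A\in\cA$, give an extension $\alpha$ of type $k$ the weight
\[
a_\alpha(B)=\theta_k\big[\omega_\alpha(A,B)+\xi_k\,\omega_\alpha(A+B,2B)\big].
\]
Since $\xi_k\le1$ whenever $\theta_k>0$,
\begin{equation}\label{dominate}
a_\alpha(B)\ls\theta_k\,\omega_\alpha(A+B,A+B).
\end{equation}
Call the type $k$, and its extensions, \emph{active} if $\kappa p^{\Delta_k}\ge vL$. The forecast is $\hat h_I=\log\cZ(\hat a)$, formed from the active extensions of $I$. It depends only on entries of $A$ and $\bB$ that meet $S_I$. It is $n^{O(1)}$-Lipschitz in $\theta$, by Lemma \ref{hardcore} and $p\ge1/n$. Let $\nu$ be the measure given by Lemma \ref{forecast}.

Now fix $A$ with $t_p(H_k,A)\ge u_k$ for all $k$. By Lemma \ref{brouwer} there are $\theta\in\Theta$ and $Q=\Lambda'(h)$ with
\begin{gather}
h_I=\sum_\alpha a_\alpha(Q)=\sum_k\theta_k\big[D_I^k(A,Q)+\xi_kD_I^k(A+Q,2Q)\big],\notag\\
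\theta_k\big(u_k-s_k(Q)\big)=\lambda_k^*\big(u_k-s_k(Q)\big)_+.\label{slack}
\end{gather}
As $h\ge0$, we have $Q\ge p$. Put $Z=A+Q\ge p$ and $\Gamma_I^k=D_I^k(Z,Z)$.

\smallskip\noindent\emph{Step 2: the regret.}
Fix $I$ and condition on $\kappa$. Let $h'$ be the sum of $a_\alpha(Q)$ over the active extensions of $I$. By \eqref{disjoint},
\begin{equation}\label{prop1}
\E\,\ee^{\hat h_I}\le\prod_{\alpha\text{ active}}\big(1+a_\alpha(Q)\big)\le\ee^{h'}.
\end{equation}
Next let $\alpha$ and $\beta=(k,j,\phi)$ be active with $\alpha\sim\beta$. Put $W=\phi^{-1}(T_\alpha)$, a nonempty subset of $V\setminus e_j$. Apply \eqref{dominate} to $a_\beta(\bB)$, and bound by $2$ the factors belonging to edges that meet $W$. Each remaining factor is indexed by an $r$-set with a vertex outside $I\cup T_\alpha$, so it is independent of $a_\alpha(\bB)$. By \eqref{overlap},
\[
\E\,\hat a_\alpha\hat a_\beta\ls(n/\kappa)^{|W|}\,a_\alpha(Q)\,\theta_k\,n^{-v}p^{-\ed_k}\prod_{e\ne e_j,\ e\cap W=\emptyset}Z_{\phi(e)}.
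\]
Given $\alpha,k,j$ and $W$, the restriction of $\phi$ to $V\setminus W$ determines $\phi$ up to $O(1)$ choices. So by \eqref{remove} with $E=E(H_k)\setminus\{e_j\}$, the sum of these terms over $\phi$ is $O\big(a_\alpha(Q)\,\theta_k\Gamma_I^k\,(\kappa p^{\Delta_k})^{-|W|}\big)$. Summing over $\alpha,k,j,W$ and using Lemma \ref{hardcore}, we find
\begin{equation}\label{prop2}
\E\,\hat h_I\ge h'-h'b,\qquad\text{where}\quad0\le b\ls\sum_{k\text{ active}}\frac{\theta_k\Gamma_I^k}{\kappa p^{\Delta_k}}.
\end{equation}
By \eqref{prop1} and \eqref{prop2}, Lemma \ref{scalar} applies to $h'$ and $\hat h_I$. The inactive types cost at most
\[
[ah_I-\Lambda(h_I)]-[ah'-\Lambda(h')]\le a(h_I-h')\ls a\sum_{k\text{ inactive}}\theta_k\Gamma^k_I.
\]
Adding the two bounds and averaging over $\kappa$ with \eqref{harmonic}, we obtain for $a\in[0,1]$
\[
R_I(a)\le O(1)\,a\sum_k\theta_k\Gamma_I^k\,\E\min\Big(1,\frac{vL}{\kappa p^{\Delta_k}}\Big)\ls a\sum_k\theta_k\zeta_k\Gamma_I^k.
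\]
The second identity in \eqref{tele} now gives
\begin{equation}\label{regret}
\sum_I\big(R_I(A_I)+R_I(Q_I)\big)\le O(1)\sum_k\theta_k\zeta_ks_k(Z).
\end{equation}

\smallskip\noindent\emph{Step 3: absorbing the regret.}
By the first identity in \eqref{tele},
\[
\langle h,A-Q\rangle=\sum_k\theta_k\big[s_k(A)-s_k(Q)+\xi_ks_k(Z)-\xi_k2^{\ed_k}s_k(Q)\big].
\]
Since $1/w_k\ls\zeta_k$, \eqref{hominj} gives $s_k(A)\ge u_k-O(\zeta_ks_k(Z))$. Choose $C_2$ so large that the terms $\theta_k\xi_ks_k(Z)$ exceed this error and the right side of \eqref{regret} together. By \eqref{slack}, $s_k(Q)\le u_k$ whenever $\theta_k>0$. Hence \eqref{key} and \eqref{slack} yield
\[
\log\frac{\nu(A)}{\mu_p(A)}\ge\Ip(Q)+\sum_k\lambda_k^*\big(u_k-s_k(Q)\big)_+-O\Big(\sum_k\lambda_k\xi_k+\log n\Big).
\]
If $\lambda_k^*\ne\lambda_k$ then $\xi_k>1$, so replacing $\lambda_k^*$ by $\lambda_k$ costs at most $u_k\lambda_k\xi_k$. Also $\lambda_k\xi_k\ls n^{r-1}L^2\log(2+w_k/L)$. We conclude from \eqref{penalty} that
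\[
\log\frac{\nu(A)}{\mu_p(A)}\ge\Phi-O\Big(n^{r-1}L^2\log\big(2+np^{\Delta_{\min}}/L\big)\Big).
\]
This holds for every $A$ in the upper tail event, and $\nu$ has total mass $1$. The right inequality in \eqref{UT} follows.\qed

\subsection{Lower bound for the upper tail probability}

\begin{lem}\label{variance}
If $Q\in\cQ$ and $Q\ge p$, then $\Var_Q\,t_p(H_k,\bA)\ls w_k^{-2}\big(\E_Q\,t_p(H_k,\bA)\big)^2$. If moreover $\E_Q\,t_p(H_k,\bA)\ge u_k(1+c_0/w_k)$ for all $k$, where $c_0\gs1$, then
\[
\UT\le\Ip(Q)+O\Big(L\big(\textstyle\sum_IQ_I\big)^{1/2}\Big).
\]
\end{lem}

\begin{proof}
Write $\bA_\phi=\prod_e\bA_{\phi(e)}$ for $\phi:V\to[n]$. The variables $\bA_\phi$ and $\bA_{\phi'}$ are independent unless $\phi'$ maps at least $r$ vertices into $\phi(V)$. In that case, choose a minimal $W\subseteq V$ such that $\psi=\phi'|_{V\setminus W}$ is injective and avoids $\phi(V)$. Then $|W|\ge r\ge2$, and $\phi,W,\psi$ determine $\phi'$ up to $O(1)$ choices. Furthermore
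\[
\E_Q\,\bA_\phi\bA_{\phi'}\le\E_Q[\bA_\phi]\prod_{e\cap W=\emptyset}Q_{\psi(e)}.
\]
Summing with \eqref{remove} bounds the variance by $O\big(w_k^{-2}s_k(Q)\,\E_Q\,t_p(H_k,\bA)\big)$, which proves the first claim.

Under the second hypothesis, the mean of $t_p(H_k,\bA)$ exceeds $u_k$ by at least a constant multiple of its standard deviation. Cantelli's inequality gives $\mu_Q(t_p(H_k,\cdot)\ge u_k)\gs1$. These events are increasing, so by Harris's inequality their intersection also has measure $\gs1$. Apply Lemma \ref{tilt}.
\end{proof}

Let $Q$ attain $\Phi$. Replacing $Q$ by $\max(Q,p)$, we may assume $Q\ge p$. By \eqref{hominj}, $s_k(Q)\ge u_k-O(1/w_k)$. Apply Lemma \ref{hub} with $u'_k=u_k(1+1/w_k)$, which is allowed because $p^{\ed_k}/w_k\le1/n$. We obtain $Q'\ge p$ with $\E_{Q'}t_p(H_k,\bA)\ge u'_k$ and $\Ip(Q')\le\Phi+O(n^{r-1}L)$. Since $n^{r/2}\le n^{r-1}$, Lemma \ref{variance} gives the left inequality in \eqref{UT}.\qed

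\section{Proof of Theorem \ref{main} -- the lower tail}\label{sec:lower}

Now $u_k=1-\delta_k\ge\eps$ and $w=np^\rho\ge1$, and $\cE$ is the lower tail event. Since $\rho\ge1/(r-1)$,
\begin{equation}\label{floor}
n^rp\ge nw^{r-1}\ge nw\ge w^2.
\end{equation}
For $\tau\in[0,1]$, convexity and $\log\frac1{1-p}\le p/\eps$ give
\begin{equation}\label{scale}
\Ip((1-\tau)Q)\le\Ip(Q)+\tau n^rp/\eps,\qquad t_p(H_k,(1-\tau)Q)\le(1-\tau)\,t_p(H_k,Q).
\end{equation}
The choice $\tau=\min\{1,\eps^{-1}\max_k(t_p(H_k,Q)-u_k)_+\}$ makes $(1-\tau)Q$ feasible for $\Psi$. If $Q\le p$, then $t_p(H_k,Q)\le s_k(Q)+O(1/n)$. So with $\lambda=n^rp/\eps^2$,
\begin{equation}\label{penalty2}
\Psi\le\Ip(Q)+\lambda\sum_k\big(s_k(Q)-u_k\big)_++O(n^{r-1}p)\qquad\text{for }Q\le p.
\end{equation}

\subsection{Upper bound for the lower tail probability}
Let $\Theta=[0,\lambda]^m$, and give an extension of type $k$ the weight $a_\alpha(B)=\theta_k\omega_\alpha(A,B)$. Use the forecast $\hat h_I=-\sum_\alpha\hat a_\alpha$ if $\kappa p^\rho\ge v$, and $\hat h_I=0$ otherwise. Let $\nu$ be given by Lemma \ref{forecast}.

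For $A\in\cE$, Lemma \ref{brouwer} provides $\theta$ and $Q=\Lambda'(h)$ with $h=-\sum_k\theta_kD^k(A,Q)$ and $\theta_k(s_k(Q)-u_k)=\lambda(s_k(Q)-u_k)_+$. Here $h\le0$, so $Q\le p$. As $s_k(A)\le u_k$, \eqref{tele} and \eqref{penalty2} give
\begin{equation}\label{gain}
\Ip(Q)+\langle h,A-Q\rangle\ge\Psi-O(n^{r-1}p).
\end{equation}

To bound the regret, condition on $\kappa$. If $\kappa p^\rho<v$, the conditional regret is $ah_I-\Lambda(h_I)\le-\log(1-p)\ls p$. Otherwise $\hat h_I$ has mean $h_I$. Since $\Lambda''\le p$ on $(-\infty,0]$, the conditional regret is then at most $p\Var(\hat h_I)$. By \eqref{disjoint} and \eqref{overlap},
\[
\Var(\hat h_I)\ls\sum_{i=1}^d(n/\kappa)^iV_{I,i}(A),\qquad V_{I,i}(A)=\lambda^2\sum_{|T_\alpha\cap T_\beta|=i}\E_{B\sim\mu_p}\,\omega_\alpha(A,B)\omega_\beta(A,B),
\]
where we used $\theta_k\le\lambda$ and $Q\le p$. The total regret in \eqref{key} is therefore at most $O(pM(A))$, where
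\[
M(A)=\sum_I\E\Big[\mathbf 1\{\kappa p^\rho<v\}+\mathbf 1\{\kappa p^\rho\ge v\}\sum_{i=1}^d(n/\kappa)^iV_{I,i}(A)\Big].
\]
This is an increasing function of $A$ that does not involve $\theta$ or $Q$.

There are $O(n^{2d-i})$ pairs of extensions of $I$ whose supports share $i$ vertices. The edges common to such a pair, including $I$, lie in a set of $r+i$ vertices. By \eqref{rho}, at most $\rho i$ of them differ from $I$. Since $\lambda n^{-v}p^{-\ed_k}\ls n^{-d}p^{1-\ed_k}$, it follows that $\E\,V_{I,i}(\bA)\ls n^{-i}p^{-\rho i}$ for $\bA\sim\mu_p$. Hence \eqref{harmonic} gives $\E\,M(\bA)\ls n^r\log(2w)/w$.

The events $\cE$ and $\{M\le2\,\E\,M(\bA)\}$ are decreasing. By the inequalities of Markov and Harris, their intersection has probability at least $\mu_p(\cE)/2$. On the intersection, \eqref{key}, \eqref{gain} and \eqref{floor} give $\log(\nu/\mu_p)\ge\Psi-O(n^rp\log(2w)/w)$. This proves the right inequality in \eqref{LT}.\qed

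\subsection{Lower bound for the lower tail probability}
Let $C_3$ be a large constant. The empty hypergraph lies in $\cE$, so $\LT\ls n^rp$, and we may assume $w\ge C_3$. Take a minimizer for $\Psi$, which we may assume is at most $p$, and multiply it by $1-C_3/w$. By \eqref{scale}, the result $Q\le p$ satisfies
\[
\Ip(Q)\le\Psi+O(C_3n^rp/w),\qquad s_k(Q)\le u_k-\eps C_3/w.
\]
Two copies of $H_k$ that share an edge and $j$ vertices share at most $1+\rho(j-r)$ edges. Together with \eqref{floor}, this gives
\[
\Var_Q\,s_k(\bA)\ls\sum_{j=r}^vn^{-j}p^{-1-\rho(j-r)}\ls(n^rp)^{-1}\le w^{-2}.
\]
Group the non-injective maps by their homomorphic images $H'$. The second condition in \eqref{rho} gives
\[
\E_Q\big[t_p(H_k,\bA)-s_k(\bA)\big]\ls\sum_{H'}n^{\ve(H')-v}p^{\ed(H')-\ed_k}\ls1/w.
\]
For large $C_3$, the inequalities of Chebyshev and Markov show that $\mu_Q(\cE)\ge1/2$. By \eqref{floor}, $\sqrt{n^rp}\le n^rp/w$, so Lemma \ref{tilt} gives the left inequality in \eqref{LT}.\qed

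\section{Proof of Theorem \ref{sharp} (sharpness)}\label{sec:sharp}

\subsection{Two vertices with the same link}
Take vertices $z,z'$ and disjoint $(r-1)$-sets $J_1,\dots,J_\Delta$ not containing them. Let $H$ have the $2\Delta$ edges $\{z\}\cup J_i$ and $\{z'\}\cup J_i$. Its maximum degree is $\Delta$, and identifying $z$ with $z'$ shows that $\rho(H)=\Delta$. Put $w=np^\Delta\ge1$. In this subsection constants may depend on $\delta$, but not on the small number $p_1$.

\smallskip\noindent\emph{Upper tail.}
Let $u=1+\delta$, and let $Q^*\ge p$ attain $\Phi$. By \eqref{penalty} with $Q\equiv p$, we have $\Phi\ls n^rp^\Delta L\ls n^rp$. Since $q\le\Ip(q)+\Lambda(1)\le\Ip(q)+2p$, it follows that $\sum_IQ_I^*\ls n^rp$. Set $\tau=1/(12\Delta uw)$ and $Q=(1-\tau)Q^*+\tau p$. Then
\[
p\le Q\le Q^*,\qquad\Ip(Q)\le(1-\tau)\Phi,\qquad t_p(H,Q)\ge(1-\tau)^{2\Delta}u\ge u-\frac1{6w}.
\]
Every map $\phi$ satisfies $\E_Q\prod_e\bA_{\phi(e)}\ge\prod_eQ_{\phi(e)}$. If $\phi$ identifies $z$ with $z'$ and nothing else, the two sides are $P$ and $P^2$, where $P=\prod_iQ_{\phi(\{z\}\cup J_i)}$. In that case $P-P^2\ge p^\Delta(1-Q_{\phi(\{z\}\cup J_1)})$. There are $(1-o(1))n^{\ve(H)-1}$ such maps, and the average entry of $Q$ is at most $1/2$ when $p_1$ is small. Therefore
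\[
\E_Q\,t_p(H,\bA)\ge t_p(H,Q)+\frac1{3w}\ge u+\frac1{6w}.
\]
Lemma \ref{variance} gives $\Phi-\UT\ge\tau\Phi-O(L\sqrt{n^rp})$. By \eqref{sizes}, $\tau\Phi\gs n^{r-1}L$. Since $\sqrt{n^rp}\le n^{r-1}\sqrt{p_1}$, the first claim of (a) follows for small $p_1$.

\smallskip\noindent\emph{Lower tail.}
Let $q=(1-\delta)^{1/(2\Delta)}p$. The constant array $q$ is feasible, so $\Psi\le\binom nr\Ip(q)$. View $A\in\cA$ as a symmetric function on $[n]^r$ that vanishes when two arguments agree. Let $\eta$ be its average, and put $c_{ij}=n^{1-r}\sum_{y\in[n]^{r-1}}A(i,y)A(j,y)$. Then $t(H,A)=n^{-2}\sum_{i,j}c_{ij}^\Delta$.

The $c_{ii}$ have average $\eta$. By Cauchy--Schwarz, the average of all the $c_{ij}$ is at least $\eta^2$. In particular $t(H,A)\ge\eta^{2\Delta}$. Use Jensen's inequality on the diagonal, and the tangent bound $c^\Delta\ge\eta^{2\Delta}+\Delta\eta^{2\Delta-2}(c-\eta^2)$ off it, to get
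\[
t(H,A)\ge\eta^{2\Delta}+\frac1n\big(\eta^\Delta-(\Delta+1)\eta^{2\Delta-1}\big).
\]
Suppose $t(H,A)\le q^{2\Delta}$. Then $\eta\le q\le p_1$, so $\eta^{2\Delta}+\eta^\Delta/(2n)\le q^{2\Delta}$ for small $p_1$. Considering the cases $\eta\ge q/2$ and $\eta<q/2$ separately, we obtain $\eta\le q(1-2c'/w)$ for some $c'=c'(\Delta)>0$. The fraction of $r$-sets that are edges of $A$ is $(1+O(1/n))\eta$, and this is at most $q(1-c'/w)$ for small $p_1$. Chernoff's bound, convexity, and $-\Ip'(q)\ge\log(p/q)\gs1$ now give
\[
\LT\ge\binom nr\Ip\big(q(1-c'/w)\big)\ge\Psi+c\,n^rp/w.
\]
This completes the proof of (a).\qed

\subsection{The two-star at a critical density}
In (b) the event is $t(K_{1,2},\bA)\ge1/4$, where $t(K_{1,2},Q)$ is the mean square of the row averages of the $n\times n$ matrix $Q$. Since $\log\frac{1-p}p=4$,
\begin{equation}\label{taylor}
\Ip(\tfrac12+x)=\Ip(\tfrac12)+4x+2x^2+K(x),\qquad\tfrac43x^4\le K(x)\ls x^4\quad(|x|\le\tfrac12).
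\end{equation}
Put $M_0=\frac{n^2}2\Ip(\frac12)$.

We first show that $\Phi\ge M_0-O(n)$. Let $Q$ be feasible, with zero diagonal, and let $X=Q-\frac12$. Let $-\tau$ be the average entry of $X$, and let $\gamma$ be the variance of its row averages. Feasibility reads $(\frac12-\tau)^2+\gamma\ge\frac14$, that is, $\gamma\ge\tau-\tau^2$. By symmetry and orthogonality, the mean square of $X$ is at least $\tau^2+2\gamma\ge2\tau-\tau^2$. If $0<\tau\le\frac12$, then \eqref{taylor} and Jensen's inequality show that the average of $\Ip(Q_{ij})-\Ip(\frac12)$ over $[n]^2$ is at least
\[
-4\tau+2(2\tau-\tau^2)+\tfrac43\tau^2(2-\tau)^2\ge\tau^2\ge0.
\]
If $\tau\le0$, this average is clearly nonnegative. The diagonal contributes $O(n)$ to the sum, and the claim follows.

Next we construct many disjoint parts of the event. Let $\eta=n^{-1/2}\log n$. Consider the vectors $a\in(\eta\mathbb Z)^n$ with $|a_i|\le n^{-1/4}$ for all $i$ and $\sum_ia_i=0$. A sum of independent symmetric unimodal integer variables has its mode at $0$, so there are $\exp((\frac14-o(1))n\log n)$ such vectors. For each one, put $\gamma=n^{-1}\sum_ia_i^2\le n^{-1/2}$ and
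\[
Q^a_{ij}=\tfrac12-\gamma+C_4/n+a_i+a_j\qquad(i\ne j),
\]
where $C_4$ is a large constant. The $i$th row average of $Q^a$ is at least $\frac12-\gamma+a_i+(C_4-1)/n$. Hence $t(K_{1,2},Q^a)\ge\frac14+C_4/(2n)$.

The entries of $Q^a-\frac12$ have average $-\gamma+O(1/n)$ and mean square $2\gamma+O(1/n)$. Off the diagonal their fourth powers are $O(1/n)$. The terms in $\gamma$ therefore cancel in \eqref{taylor}, and $\Ip(Q^a)\le M_0+O(n)$.

Let $\cE_a$ be the event that $t(K_{1,2},\bA)\ge\frac14$ and that $|\deg(i)/n-\frac12-a_i|<\eta/2$ for all $i$. These events are pairwise disjoint. By Lemma \ref{variance}, $t(K_{1,2},\bA)$ has variance $O(n^{-2})$ under $\mu_{Q^a}$, uniformly in $C_4$ for large $n$. The inequalities of Chebyshev and Hoeffding thus give $\mu_{Q^a}(\cE_a)\ge1/2$ when $C_4$ is large. By Lemma \ref{tilt}, $\mu_p(\cE_a)\ge\exp(-M_0-O(n))$. Summing over $a$ gives $\UT\le M_0-(\frac14-o(1))n\log n$, which proves (b).\qed

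\end{document}
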